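\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vb}{\bar v}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Radiation damping and soliton resolution for a particle\\
in a Klein-Gordon field via higher harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long time behaviour of all finite energy solutions for a
relativistic particle coupled to a Klein-Gordon field in three space dimensions.
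The acceleration tends to zero, and in the absence of external forces every
solution splits into a soliton and a free wave, up to an error that vanishes in
the energy norm. Neither the coupling nor the data need to be small. We only
assume that the zero set of the Fourier transform of the charge density has area
zero, which is weaker than the customary Wiener condition. The main obstacle is
the mass gap, which prevents slow oscillations from radiating at their own
frequency. We overcome it by means of the higher harmonics that the nonlinear
coupling generates: an analytic continuation in frequency and amplitude shows
that a trajectory which emits no high frequency waves is a straight line.
\end{abstract}

\section{Introduction}
An accelerated charge radiates. It is therefore expected to settle down to
uniform motion or to rest, although particle and field together form a
conservative system. Establishing this radiation damping for arbitrary initial
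states is a model case of the soliton resolution problem for Hamiltonian wave
equations.

For massless fields, such results are available under the Wiener condition that
the Fourier transform of the charge density has no zeros. See \cite{KSK97,KS98}
for the scalar wave equation, \cite{KS00,IKM04} for Maxwell's equations, and the
monographs \cite{Spohn,KK22}. The proofs use the strong Huygens principle and the
fact that waves of every nonzero frequency propagate. A field of mass $m>0$ has
neither property: frequencies in the gap $(-m,m)$ do not propagate at all. To our
knowledge, all results for the massive case are perturbative. Imaikin, Komech and
Markowich \cite{IKM03} obtain soliton asymptotics for weak coupling and decaying
initial fields. Imaikin, Komech and Vainberg \cite{IKV06} obtain them under the
Wiener condition, for data that are close to a soliton in a weighted norm. The
case of large coupling and large data has, as far as we know, remained open, and
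we settle it here.

Our approach comes from nonlinear ultrasound imaging. Kaltenbacher \cite{Kal25}
shows that two sources suffice to locally identify two coefficient functions in
the Jordan-Moore-Gibson-Thompson equation, because the nonlinearity spreads an
excitation over all multiples of its frequency. That proof interpolates the
higher harmonics by an analytic function of the frequency, reads off the unknowns
at distinguished complex points, and gains further information by modulating the
amplitude. We transfer this idea to radiation damping. The unknown is now the
trajectory $q$ of the particle, and the observation is the emitted radiation. The
source of the field depends on $q$ through the factor $e^{-ik\cdot q(t)}$, where
$k$ is the wave vector. Hence even a slow sinusoidal motion contains every
multiple of its frequency, the high multiples lie above the gap, and $k$ acts as
an amplitude that can be modulated. We will see that the high frequencies alone
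detect every nonuniform motion, whether or not it is periodic or bounded.

Higher harmonics also underlie the nonlinear Fermi golden rule for small solutions
\cite{SW99}, and the global attraction theorem of Komech and Komech \cite{KK07}
for a nonlinear oscillator attached to a Klein-Gordon field. From \cite{KK07} we
borrow the strategy of classifying limit trajectories. The tool used there, the
Titchmarsh convolution theorem, relies on a polynomial nonlinearity acting at a
fixed point. In its place we use the growth of entire functions, which has also
served to exclude nonradiating states in a linear ionization model \cite{CLS08}.

\medskip

The field $\phi$, the position $q$ and the momentum $p$ of the particle obey
\begin{equation}\label{model}
\begin{aligned}
&\phi_{tt}-\Delta\phi+m^2\phi+\rho(x-q(t))=0\quad\text{in }\R\times\R^3,\\
&\dot q=\frac{p}{\sqrt{1+|p|^2}},\qquad
\dot p=-\nabla V(q)+\int\phi(t,x)\,\nabla\rho(x-q)\,dx .
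\end{aligned}
\end{equation}
Here $m>0$, the charge density $\rho$ is a real function in the Schwartz class
$\cS$, and the external potential satisfies
\begin{equation}\label{condV}
\begin{gathered}
V\in C^\infty(\R^3),\quad \inf V>-\infty,\\
\partial^\alpha V\text{ is bounded on }\{V\le E\}
\text{ for all }|\alpha|\ge1,\ E\in\R .
\end{gathered}
\end{equation}
This includes $V=0$ and every smooth confining potential, that is, one with
$V(x)\to\infty$ as $|x|\to\infty$. We write $\Phi=(\phi,\pi)$ with $\pi=\phi_t$.
If $V=0$, then for each $|v|<1$ there is a soliton $q=vt$,
$\Phi=\Phi_v(x-vt)$, where
\[
\Phi_v=(\phi_v,-v\cdot\nabla\phi_v),\qquad
\hat\phi_v(k)=-\frac{\hat\rho(k)}{m^2+|k|^2-(k\cdot v)^2}.
\]
Let $\cZ=\{k\in\R^3:\hat\rho(k)=0\}$, and let \emph{area} mean two-dimensional
Hausdorff measure. The Wiener condition reads $\cZ=\emptyset$. We replace it by
\begin{equation}\label{W}
\cZ\text{ has area zero},
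\end{equation}
and for part of the results by the even weaker condition
\begin{equation}\label{Winf}
\cZ\cap\{|k|\ge k_0\}\text{ has area zero for some }k_0\ge0 .
\end{equation}

Our contribution is twofold. We show
\begin{itemize}
\item that the acceleration of every finite energy solution tends to zero, and
that the field near the particle approaches a soliton, see
Section~\ref{sec:relax};
\item that for $V=0$ every finite energy solution resolves into one soliton and a
free wave, see Section~\ref{sec:resolution}.
\end{itemize}
Both rest on a classification of the trajectories that do not radiate, which is
the subject of Section~\ref{sec:rigid}.

\begin{remark}[admissible charge densities]
Gaussians satisfy \eqref{W}. So does a residual set of real smooth functions
supported in a given closed ball. Indeed, for $k\ne0$ the real linear map
$\rho\mapsto\hat\rho(k)\in\C$ is onto. By the parametric transversality theorem,
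the set of $\rho$ for which $0$ is a regular value of $\hat\rho$ on
$\{1/n\le|k|\le n\}$ is therefore open and dense for each $n$. If $\rho$ lies in
all of these sets, then $\cZ\setminus\{0\}$ is a one-dimensional manifold.

For radial $\rho$, condition \eqref{W} means $\hat\rho(k)\ne0$ for $k\ne0$.
Radial densities whose transform vanishes on arbitrarily large spheres are not
covered by our results. Remark~\ref{rem:circle} shows that some assumption on
$\cZ$ is needed.
\end{remark}

To pass to frequency domain, we set
\[
\omega=\omega(k)=\sqrt{m^2+|k|^2},\qquad a=\omega\hat\phi+i\hat\pi,
\]
so that $\phi=\Re\mathcal F^{-1}(a/\omega)$ and $\pi=\Im\mathcal F^{-1}a$. Then
\eqref{model} becomes
\begin{equation}\label{freq}
\begin{aligned}
&\frac{d}{dt}\bigl(e^{i\omega t}a\bigr)=-i\hat\rho\,e^{i\omega t-ik\cdot q},\\
&\dot q=\frac{p}{\sqrt{1+|p|^2}},\qquad \dot p=-\nabla V(q)+f,\qquad
f=\Im\int\frac{k}{\omega}\,\overline{\hat\rho}\,e^{ik\cdot q}a\,dk .
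\end{aligned}
\end{equation}
The soliton field $\Phi_v(\cdot-q)$ corresponds to $a=S_ve^{-ik\cdot q}$, where
\begin{equation}\label{Sv}
S_v=-\frac{\hat\rho}{\Omega_v},\qquad
\Omega_v(k)=\omega(k)-k\cdot v\ge(1-|v|)\,\omega(k).
\end{equation}
For this field the integrand in $f$ is real, so that it exerts no force.

\subsubsection*{Some Notation}
The Fourier transform $\mathcal Fg=\hat g$ is normalized to be unitary, and the
product $k\cdot x$ is bilinear also for complex vectors. The energy space
$\cE=H^1(\R^3)\times L^2(\R^3)$ of real fields carries the norm
\[
\|\Phi\|_{\cE}^2=\int\bigl(m^2\phi^2+|\nabla\phi|^2+\pi^2\bigr)\,dx=\|a\|_{L^2}^2 .
\]
Restricting the integral to $B_R=\{|x|<R\}$ defines $\|\Phi\|_{\cE(B_R)}$. The
free Klein-Gordon group $U_0(t)$ acts on $a$ as multiplication by
$e^{-i\omega t}$. A finite energy solution is a solution of \eqref{freq} for
which $(e^{i\omega t}a,q,p)$ is a $C^1$ function of $t$ with values in
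$L^2\times\R^6$.

We will often use the classical dispersive estimate \cite[Section 7.2]{Hor97}
\begin{equation}\label{disp}
\sup_{x\in\R^3}\Bigl|\int g(k)\,e^{i\omega t+ik\cdot x}\,dk\Bigr|
\le C(g)\,(1+|t|)^{-3/2},\qquad g\in\cS,\ t\in\R,
\end{equation}
where $C(g)$ is bounded on bounded subsets of $\cS$. By density, it implies
\begin{equation}\label{weak}
\sup_{x\in\R^3}\Bigl|\int b\,g\,e^{i\omega t+ik\cdot x}\,dk\Bigr|\to0
\quad\text{as }|t|\to\infty
\end{equation}
for every $b\in L^2$, uniformly for $g$ in bounded subsets of $\cS$.

\subsubsection*{Main Results}
The first theorem establishes radiation damping in a general external potential.

\begin{theorem}\label{thm:relax}
Assume \eqref{condV} and \eqref{Winf}. For any initial state in $\cE\times\R^6$
and any $R>0$, the solution of \eqref{model} satisfies
\begin{equation}\label{relax}
\ddot q(t)\to0,\qquad \nabla V(q(t))\to0,\qquad
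\|\Phi(t,q(t)+\cdot)-\Phi_{\dot q(t)}\|_{\cE(B_R)}\to0
\end{equation}
as $t\to\pm\infty$. If $V$ is confining, then also $\dot q(t)\to0$. If, moreover,
the critical points of $V$ are isolated, then $q(t)$ converges to critical points
$q_\pm$, and $\Phi(t)\to\Phi_0(\cdot-q_\pm)$ in $\cE(B_R)$.
\end{theorem}

Without external forces the velocity converges, and the local statement about the
field can be upgraded to a global one.

\begin{theorem}\label{thm:resolution}
Assume $V=0$ and \eqref{W}. For any initial state in $\cE\times\R^6$, the
solution of \eqref{model} satisfies $\ddot q\in L^2(\R)$, and there are
velocities $|v_\pm|<1$ and fields $\Psi_\pm\in\cE$ such that
\begin{equation}\label{resolution}
\dot q(t)\to v_\pm,\qquad
\|\Phi(t)-\Phi_{v_\pm}(\cdot-q(t))-U_0(t)\Psi_\pm\|_{\cE}\to0
\quad\text{as }t\to\pm\infty .
\end{equation}
\end{theorem}

In contrast to \cite{IKM03,IKV06}, these theorems require no smallness and no
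spatial decay of the data beyond finite energy. On the other hand, they give no
rates, and we make no claim about $q(t)-v_\pm t$. Since \eqref{model} is
invariant under time reversal, it suffices to consider $t\to+\infty$.

\section{Rigidity of nonradiating trajectories}\label{sec:rigid}
This section does not use the equation of motion of the particle. We assume
\eqref{Winf} and consider any curve $q\in C^\infty(\R;\R^3)$ with
$|\dot q|\le\vb<1$. We call it \emph{nonradiating} if
\begin{equation}\label{nonrad}
\int_\R\Bigl(\int g(k)\,e^{i\omega s-ik\cdot q(s)}\,dk\Bigr)ds=0
\quad\text{for all }g\in C_c^\infty(\R^3\setminus\cZ).
\end{equation}
The outer integral converges absolutely by \eqref{disp}. Replacing $q$ by
$q(s_0+\cdot)-q(s_0)$ only multiplies $g$ by a smooth function of modulus one,
and hence preserves \eqref{nonrad}.

\begin{remark}[periodic trajectories]
If $q$ has period $2\pi/\nu$, then there is a multiharmonic expansion
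\begin{equation}\label{multiharmonic}
e^{-ik\cdot q(s)}=\sum_{n\in\mathbb Z}J_n(k)\,e^{-in\nu s},
\end{equation}
and \eqref{nonrad} requires $J_n$ to vanish on the sphere $\omega(k)=n\nu$,
outside $\cZ$, whenever $n\nu>m$. For $q(s)=A\sin(\nu s)$, $A\in\R^3$, the
coefficient $J_n(k)$ is the Bessel function of order $n$ at $k\cdot A$. So this
motion radiates at all sufficiently high harmonics unless $A=0$. For a general
curve we have no such expansion, and we work directly with the analytic function
of the frequency that takes its place.
\end{remark}

Let $q$ be nonradiating with $q(0)=0$. We split $q=(q_1,y)$ and $k=(k_1,\xi)$
with $y,\xi\in\R^2$. The map $s\mapsto u=s-q_1(s)$ is a diffeomorphism of $\R$,
and we regard
\[
y,\qquad w=s+q_1,\qquad \sigma=\frac{ds}{du}
\]
as functions of $u$. Primes denote derivatives with respect to $u$. With
$\beta=2/(1-\vb)$ we have
\[
0<\sigma\le\beta/2,\qquad |w(u)|\le\beta|u|,\qquad y(0)=0 .
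\]
For fixed $\xi$, the map $k_1\mapsto\lambda=(\omega+k_1)/2$ is a diffeomorphism
from $\R$ onto $(0,\infty)$. In terms of $\mu(\xi)=m^2+\xi\cdot\xi$, it gives
$\omega=\lambda+\mu/(4\lambda)$ and $k_1=\lambda-\mu/(4\lambda)$. The phase in
\eqref{nonrad} thus becomes
\begin{equation}\label{phase}
\omega s-k\cdot q(s)=\theta(\lambda,\xi,u)
:=\lambda u+\frac{\mu(\xi)}{4\lambda}\,w(u)-\xi\cdot y(u).
\end{equation}
Here $\lambda$ plays the role of the frequency, and $\xi$ that of the amplitude.
We use the right hand side to define $\theta$ for all $\lambda\in\C\setminus\{0\}$,
and we set
\[
Q=(-1,1)^2,\qquad \lambda_0=\max\bigl\{2k_0,\sqrt{(m^2+2)\beta/2}\,\bigr\}.
\]
For $\xi\in Q$ and $|\lambda|\ge\lambda_0$ we have
$\mu|w|/(4|\lambda|^2)\le|u|/2$, and consequently
\begin{equation}\label{phaseest}
\Im\theta\ge\tfrac12u\Im\lambda\ \text{ if }u\Im\lambda\ge0,\qquad
|\partial_\lambda\theta|\ge\tfrac12|u|,\qquad
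|\partial_\lambda^j\theta|\le C_j|u|\quad(j\ge1).
\end{equation}
Moreover, real $\lambda\ge\lambda_0$ correspond to $k_1\ge3\lambda/4\ge k_0$.

\medskip

We begin with the \textbf{analytic continuation in the frequency}. For $\xi\in Q$
and $|\lambda|>\lambda_0$, define the Carleman type transform
\[
F(\lambda,\xi)=
\begin{cases}
\displaystyle\phantom{-}\int_0^\infty e^{i\theta}\sigma\,du&\text{if }\Im\lambda>0,\\[2ex]
\displaystyle-\int_{-\infty}^0e^{i\theta}\sigma\,du&\text{if }\Im\lambda<0 .
\end{cases}
\]
By \eqref{phaseest}, it is holomorphic in $\lambda$ off the real axis, and
\begin{equation}\label{Fbound}
|F(\lambda,\xi)|\le\beta/|\Im\lambda| .
\end{equation}

\begin{lemma}\label{lem:F}
For each $\xi\in Q$, the function $F(\cdot,\xi)$ extends holomorphically to
$\{|\lambda|>\lambda_0\}$, and
\begin{equation}\label{laurent}
F(\lambda,\xi)=\sum_{n=0}^\infty A_n(\xi)\,\lambda^{-n-1},\qquad
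|A_n(\xi)|\le11\beta\,(3\lambda_0)^n .
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi\in C_c^\infty(\R\setminus[-\lambda_0,\lambda_0])$. Two integrations by
parts and \eqref{phaseest} give
\[
\Bigl|\int e^{i\theta(\lambda\pm i\varepsilon,\xi,u)}\psi(\lambda)\,d\lambda\Bigr|
\le C(1+|u|)^{-2}\quad\text{for }\pm u\ge0,
\]
uniformly in $\varepsilon\in[0,1]$ and $\xi\in Q$. By dominated convergence, the
boundary values $F(\lambda\pm i0,\xi)$ exist as distributions in $\lambda$. Their
difference, applied to $\psi$, equals
\[
N_\psi(\xi)=\int_\R\Bigl(\int e^{i\theta(\lambda,\xi,u)}\psi(\lambda)\,d\lambda\Bigr)
\sigma(u)\,du,
\]
which is a continuous function of $\xi\in Q$. We claim that $N_\psi=0$.

Suppose first that $\psi$ is supported in $(\lambda_0,\infty)$. Let $Q_\psi$ be
the set of $\xi\in Q$ such that $(\lambda-\mu(\xi)/(4\lambda),\xi)\in\cZ$ for
some $\lambda\in\operatorname{supp}\psi$. This set is closed in $Q$. It lies in
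the orthogonal projection of $\cZ\cap\{|k|\ge k_0\}$ to the $\xi$ plane, so it is
a null set by \eqref{Winf}. For $\chi\in C_c^\infty(Q\setminus Q_\psi)$, the
function $g(k)=\psi(\lambda(k))\,\chi(\xi)\,\partial\lambda/\partial k_1$ is
admissible in \eqref{nonrad}, and this yields $\int N_\psi\chi\,d\xi=0$. Thus
$N_\psi$ vanishes on the dense set $Q\setminus Q_\psi$, and by continuity on $Q$.
The case of $\psi$ supported in $(-\infty,-\lambda_0)$ follows by complex
conjugation, since $\theta(-\lambda,-\xi,u)=-\theta(\lambda,\xi,u)$ for real
arguments.

Two holomorphic functions on opposite sides of a real interval, which obey
\eqref{Fbound} and have the same distributional boundary values, continue each
other \cite[Section 3.1]{Hor90}. This proves the first assertion.

To estimate $F$ near the real axis, let $x\in\R$, $|x|\ge2\lambda_0$ and
$r=|x|/4$. On the circle $|\lambda-x|=r$ we have
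$|(\lambda-x)^2-r^2|=2r|\Im\lambda|$. By \eqref{Fbound} and the maximum
principle, $|((\lambda-x)^2-r^2)F|\le2r\beta$ in the enclosed disc. Hence
$|F|\le8\beta/(3r)$ for $|\lambda-x|\le r/2$. We use this with $x=\Re\lambda$ if
$|\Im\lambda|<|\lambda|/10$, and \eqref{Fbound} otherwise, to obtain
$|F|\le11\beta/|\lambda|$ for $|\lambda|\ge3\lambda_0$. Cauchy's estimates now
give \eqref{laurent}.
\end{proof}

The next step is an \textbf{amplitude modulation}. The coefficients $A_n$ turn out
to be polynomials in $\xi$, so we may evaluate them at complex amplitudes. At the
points $\xi=im\eta$, where $\eta$ belongs to the unit circle
$\mathbb S^1\subset\R^2$, we have $\mu(\xi)=0$. There the mass term drops out of
\eqref{phase}.

\begin{lemma}\label{lem:h}
For every $\eta\in\mathbb S^1$, the function
\[
h_\eta(u)=\sigma(u)\,e^{m\,\eta\cdot y(u)},\qquad u\in\R,
\]
is the restriction of an entire function of exponential type.
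\end{lemma}
\begin{proof}
For $\xi\in Q$ and $\tau>\lambda_0$ we have
\[
F(i\tau,\xi)=\int_0^\infty e^{-\tau u}\,\sigma\,e^{-i\xi\cdot y}\,
e^{\mu(\xi)w/(4\tau)}\,du .
\]
By \eqref{phaseest}, the integral over $[1,\infty)$ is $O(e^{-\tau/2})$. On
$[0,1]$ we expand the last exponential in powers of $1/\tau$ and integrate by
parts repeatedly. This gives the asymptotic expansion
$F(i\tau,\xi)\sim\sum_nP_n(\xi)\tau^{-n-1}$ as $\tau\to\infty$, with
\begin{equation}\label{Pn}
P_n(\xi)=\sum_{j=0}^n\frac{\mu(\xi)^j}{4^j\,j!}\,
\frac{d^{\,n-j}}{du^{n-j}}\Bigl(\sigma\,w^j\,e^{-i\xi\cdot y}\Bigr)\Big|_{u=0}.
\end{equation}
Since $y(0)=0$, this is a polynomial in $\xi$ of degree at most $2n$. Asymptotic
expansions are unique, so \eqref{laurent} implies
\[
|P_n(\xi)|=|A_n(\xi)|\le11\beta\,(3\lambda_0)^n,\qquad \xi\in Q .
\]

By Bernstein's lemma \cite[Section 5.5]{Ransford}, a polynomial of degree at most
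$N$ that is bounded by $M$ on $(-1,1)$ is bounded by $M(2|z|+1)^N$ at $z\in\C$.
Applying this to both components of $\xi$, we get
\[
|P_n(im\eta)|\le11\beta\,\Lambda^n,\qquad \Lambda:=3\lambda_0\,(2m+1)^4 .
\]
Because $\mu(im\eta)=0$, only the term $j=0$ remains in \eqref{Pn}, and it equals
$h_\eta^{(n)}(0)$.

The constants $\beta$ and $\Lambda$ depend only on $\vb$, $m$ and $k_0$. We may
therefore apply the same estimate to all the nonradiating curves
$q(s_0+\cdot)-q(s_0)$, which yields
\[
|h_\eta^{(n)}(u)|\le11\beta\,\Lambda^n\,e^{m\,\eta\cdot y(u)},
\qquad u\in\R,\ n\ge0 .
\]
By Taylor's theorem, $h_\eta$ coincides on $\R$ with its Taylor series at $0$.
This series converges for all $u\in\C$ and is bounded by
$11\beta e^{\Lambda|u|}$.
\end{proof}

It remains to see that such a \textbf{limitation of the bandwidth} is incompatible
with the harmonics generated by the exponential in $h_\eta$, unless $y$ is an
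affine function of $u$.

\begin{proposition}\label{prop:rigid}
Assume \eqref{Winf}. Every nonradiating curve $q\in C^\infty(\R;\R^3)$ with
$\sup|\dot q|<1$ satisfies $\ddot q\equiv0$.
\end{proposition}
\begin{proof}
We may assume $q(0)=0$. On the real line the functions $h_\eta$ are positive, and
\begin{equation}\label{logder}
2m\,\eta\cdot y'=\frac{h_\eta'}{h_\eta}-\frac{h_{-\eta}'}{h_{-\eta}},
\qquad \eta\in\mathbb S^1 .
\end{equation}
Taking for $\eta$ the two coordinate vectors, we see from Lemma~\ref{lem:h} that
$y'$ extends to a meromorphic $\C^2$-valued function on $\C$ with at most simple
poles. By the identity theorem, \eqref{logder} then holds on $\C$ for every
$\eta$.

Let $r\in\C^2$ be the residue of $y'$ at some point. By \eqref{logder},
$2m\,\eta\cdot r$ is the difference of the orders of vanishing of $h_\eta$ and
$h_{-\eta}$ at this point. It is thus an integer valued, continuous and odd
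function of $\eta$ on the connected set $\mathbb S^1$, and so it vanishes.
Therefore $h_\eta$ and $h_{-\eta}$ have the same zeros, with the same
multiplicities. Both have order at most one. By Hadamard's factorization theorem,
their quotient is the exponential of an affine function. On the real line this
quotient is $e^{2m\,\eta\cdot y}$, so $y'=\dot y/(1-\dot q_1)$ is constant.

Condition \eqref{Winf} is invariant under rotations, so any unit vector $e$ can
serve as the first coordinate axis. We have thus shown that
\[
\frac{\dot q(s)-(e\cdot\dot q(s))\,e}{1-e\cdot\dot q(s)}
\quad\text{is independent of $s$, for every unit vector }e .
\]
First choose $e=e_0$ such that $\dot q(0)\in\R e_0$. The expression then vanishes
at $s=0$, so $\dot q(s)\in\R e_0$ for all $s$. Now choose $e$ orthogonal to
$e_0$. The expression then equals $\dot q(s)$, which is therefore constant.
\end{proof}

\section{Relaxation of the acceleration: proof of Theorem~\ref{thm:relax}}
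\label{sec:relax}
We will apply Proposition~\ref{prop:rigid} to limits of time translates of a
solution. The compactness needed for this comes from the following standard
\textbf{a priori bounds}, cf.\ \cite{KSK97,IKM03}. The energy and the total
momentum are
\[
\mathcal H=\tfrac12\|a\|_{L^2}^2+\mathcal U+\sqrt{1+|p|^2}+V(q),\qquad
\mathcal P=p+\frac12\int\frac k\omega\,|a|^2\,dk,
\]
where $\mathcal U=\Re\int\omega^{-1}\overline{\hat\rho}\,e^{ik\cdot q}a\,dk$.

\begin{lemma}\label{lem:apriori}
Assume \eqref{condV}. Each initial state in $\cE\times\R^6$ gives rise to a unique
global finite energy solution. It conserves $\mathcal H$, and also $\mathcal P$
if $V=0$. Moreover, $q$ is smooth, and
\[
\sup_t\|a(t)\|_{L^2}<\infty,\qquad \vb:=\sup_t|\dot q(t)|<1,\qquad
\sup_t|q^{(j)}(t)|<\infty\quad(j\ge1).
\]
\end{lemma}
\begin{proof}
System \eqref{freq} is an ordinary differential equation for
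$(e^{i\omega t}a,q,p)\in L^2\times\R^6$. Its right hand side is continuous in
time and Lipschitz on bounded sets, so it has a unique local solution. For
$g\in\cS$, put $X_g=\int g\,e^{ik\cdot q}a\,dk$. The first equation in
\eqref{freq} gives
\begin{equation}\label{Xg}
\dot X_g=-iX_{\omega g}+i\sum_{l=1}^3\dot q_l\,X_{k_lg}-i\int g\hat\rho\,dk,
\end{equation}
as well as
\begin{equation}\label{balance}
\frac{d}{dt}\Bigl(\tfrac12\|a\|_{L^2}^2+\mathcal U\Bigr)=-\dot q\cdot f,\qquad
\frac{d}{dt}\,\frac12\int\frac k\omega\,|a|^2\,dk=-f .
\end{equation}
The conservation laws follow from \eqref{balance}. As
$|\mathcal U|\le\|\hat\rho/\omega\|_{L^2}\|a\|_{L^2}$ and $V$ is bounded below,
the energy controls $\|a\|_{L^2}$, $|p|$ and $V(q)$. Hence the solution is global,
$\vb<1$, and each $X_g$ is bounded. The components of $f$ are of the form
$\Im X_g$. Using \eqref{Xg} and \eqref{condV}, we obtain the existence and
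boundedness of all higher derivatives of $p$ and $q$ by induction.
\end{proof}

As in \cite{KSK97}, the decisive physical input is that only a finite amount of
energy can be radiated. We use it to show that \textbf{limit trajectories do not
radiate}.

\begin{lemma}\label{lem:limit}
Suppose that $t_n\to\infty$ and that $q_n=q(t_n+\cdot)-q(t_n)$ converges locally
uniformly to $q_\infty$. Then $q_\infty$ satisfies \eqref{nonrad}.
\end{lemma}
\begin{proof}
The function $c(t)=e^{i\omega t}a(t)$ is bounded in $L^2$, so $c(T_j)$ converges
weakly to some $c_\infty$ along a sequence $T_j\to\infty$. Given
$g\in C_c^\infty(\R^3\setminus\cZ)$, set
\[
g_n=\frac{g}{\hat\rho}\;e^{-i\omega t_n+ik\cdot q(t_n)}\in C_c^\infty(\R^3).
\]
We multiply the first equation in \eqref{freq} by $g_n$, integrate over $k$ and
over $0\le t\le T_j$, and let $j\to\infty$. In view of \eqref{disp}, this gives
\[
\int\bigl(c_\infty-c(0)\bigr)g_n\,dk
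=-i\int_{-t_n}^\infty\Bigl(\int g\,e^{i\omega s-ik\cdot q_n(s)}\,dk\Bigr)ds .
\]
Now let $n\to\infty$. The left hand side tends to zero by \eqref{weak}. On the
right hand side, \eqref{disp} bounds the inner integral by
$C(g)(1+|s|)^{-3/2}$, independently of $n$. Dominated convergence yields
\eqref{nonrad} for $q_\infty$.
\end{proof}

To obtain information on the field, we \textbf{subtract the instantaneous
soliton}, following \cite{KKS99,IKM03}. Let
\[
v=\dot q,\qquad b=a-S_ve^{-ik\cdot q},\qquad
G_v=-\nabla_vS_v=\frac{k\,\hat\rho}{\Omega_v^2}.
\]
Thus $b(t)$ corresponds to the field $\Phi(t)-\Phi_{v(t)}(\cdot-q(t))$. By
\eqref{Sv}, $S_v$ and $G_v$ stay in a bounded subset of $\cS$ for $|v|\le\vb$.
Since $\Omega_vS_v=-\hat\rho$, the first equation in \eqref{freq} turns into
\begin{equation}\label{duhamel}
e^{i\omega t}b(t)=b(0)+\int_0^te^{i\omega s-ik\cdot q(s)}\,G_{v(s)}\cdot\dot v(s)\,ds .
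\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
Suppose that $|\ddot q(t_n)|\ge\varepsilon>0$ for a sequence $t_n\to\infty$. By
Lemma~\ref{lem:apriori} and the Arzel\`a-Ascoli theorem, a subsequence of
$q(t_n+\cdot)-q(t_n)$ converges locally uniformly with all derivatives. The limit
$q_\infty$ is smooth and satisfies $|\dot q_\infty|\le\vb$ and
$|\ddot q_\infty(0)|\ge\varepsilon$. It is nonradiating by Lemma~\ref{lem:limit},
which contradicts Proposition~\ref{prop:rigid}. Hence $\ddot q(t)\to0$.

According to \eqref{duhamel}, the field $\Phi(t)-\Phi_{v(t)}(\cdot-q(t))$ is the
sum of a free wave of finite energy and a Duhamel term. The energy of the free
wave in $q(t)+B_R$ tends to zero. This follows from \eqref{disp} if
$b(0)\in\cS$, and by approximation in $L^2$ in general. Again by \eqref{disp},
the components $\phi$, $\nabla\phi$ and $\pi$ of the Duhamel term are bounded,
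uniformly in $x$, by
\[
C\int_0^t(1+t-s)^{-3/2}\,|\dot v(s)|\,ds,
\]
which tends to zero because $\dot v$ does. This proves the third limit in
\eqref{relax}.

The soliton field exerts no force, so that
\[
f(t)=\int\bigl(\phi(t,q(t)+x)-\phi_{v(t)}(x)\bigr)\nabla\rho(x)\,dx .
\]
The first factor is bounded in $L^2$ and tends to zero locally, whence
$f(t)\to0$. As $\ddot q\to0$ and $|\dot q|\le\vb$, we also have $\dot p\to0$.
Therefore $\nabla V(q)=f-\dot p\to0$.

If $V$ is confining, then $q$ is bounded. For every $L>0$, Taylor's formula gives
\[
|\dot q(t)|\le\frac2L\sup|q|+L\sup_{[t,t+L]}|\ddot q|,
\]
so $\dot q(t)\to0$. The limit points of $q(t)$ form a nonempty compact connected
set of critical points of $V$. If these are isolated, the set is a single point
$q_+$. The convergence of the field then follows from \eqref{relax} and the
continuity of $(v,q)\mapsto\Phi_v(\cdot-q)\in\cE$.
\end{proof}

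\begin{remark}[radiationless orbits]\label{rem:circle}
Theorem~\ref{thm:relax} fails without any assumption on $\cZ$, for the same
reason as in the classical examples of radiationless motion
\cite{Schott,Goedecke}. Let $\hat\rho$ be radial and supported in
$\{|k|\le k_*\}$. Take $\nu>(m^2+k_*^2)^{1/2}$, $0<r<1/\nu$ and
$q(t)=r(\cos\nu t,\sin\nu t,0)$. With $J_n$ from \eqref{multiharmonic},
\[
a(t)=-\hat\rho\sum_{n\in\mathbb Z}\frac{J_n(k)}{\omega-n\nu}\,e^{-in\nu t}
\]
solves the field equation, since no denominator vanishes on the support of
$\hat\rho$. This field rotates rigidly with $q$ and is even in $k_3$. So $f_3=0$,
and \eqref{balance} gives $\dot q\cdot f=0$. Hence $f=f_*\,q/r$ with a constant
$f_*$. For any smooth radial confining $V$ whose radial derivative at $|x|=r$
equals $f_*+r\nu^2(1-r^2\nu^2)^{-1/2}$, we obtain a solution of \eqref{model}
with $|\ddot q|\equiv r\nu^2$.
\end{remark}

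\section{Soliton resolution: proof of Theorem~\ref{thm:resolution}}
\label{sec:resolution}
From now on we assume $V=0$ and \eqref{W}. Relaxation alone does not imply
convergence of the velocity. We will improve it to $\dot v\in L^2(0,\infty)$,
which makes the integral in \eqref{duhamel} converge. Conservation of momentum
then determines the final velocity.

Inserting \eqref{duhamel} into the formula for $f$, we find that $z=\dot v$
satisfies the exact linear equation
\begin{equation}\label{volterra}
B(v(t))\,z(t)+\int_0^tK(t,s)\,z(s)\,ds=f_0(t),\qquad t\ge0,
\end{equation}
with
\begin{align*}
B(v)&=\frac{I}{(1-|v|^2)^{1/2}}+\frac{vv^T}{(1-|v|^2)^{3/2}}\ge I,\\
K(t,s)&=\int\frac{kk^T|\hat\rho|^2}{\omega\,\Omega_{v(s)}^2}\,
\sin\bigl(\omega(t-s)-k\cdot(q(t)-q(s))\bigr)\,dk,\\
f_0(t)&=\Im\int\frac k\omega\,\overline{\hat\rho}\,
e^{-i\omega t+ik\cdot q(t)}\,b(0)\,dk .
\end{align*}
For a uniform motion with velocity $v$, the kernel reduces to $K_v(t-s)$, where
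\[
K_v(\tau)=\int\frac{kk^T|\hat\rho|^2}{\omega\,\Omega_v^2}\,\sin(\Omega_v\tau)\,dk .
\]
We extend $K(t,s)$ by zero to $s>t$, and $K_v(\tau)$ by zero to $\tau<0$. By
\eqref{disp}, for $|v|\le\vb$,
\begin{equation}\label{kappa}
|K(t,s)|\le\kappa(t-s),\qquad |K_v(\tau)|\le\kappa(\tau),\qquad
\kappa(\tau):=C(1+\tau)^{-3/2}\,\mathbf 1_{\tau\ge0}.
\end{equation}

\medskip

The right hand side of \eqref{volterra} is controlled by a \textbf{smoothing
estimate along the trajectory}, in the spirit of Kato \cite{Kato66}.

\begin{lemma}\label{lem:smooth}
Let $s\mapsto g_s$ be a continuous map from $[0,\infty)$ into a bounded subset of
$\cS$. Then
\begin{equation}\label{smooth}
\Bigl\|\int_{t_1}^{t_2}\zeta(s)\,g_s\,e^{i\omega s-ik\cdot q(s)}\,ds\Bigr\|_{L^2(\R^3)}
\le C\,\|\zeta\|_{L^2(t_1,t_2)}
\end{equation}
for all $0\le t_1<t_2$ and $\zeta\in L^2(t_1,t_2)$. In particular,
$f_0\in L^2(0,\infty)$.
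\end{lemma}
\begin{proof}
The products $g_s\overline{g_t}$ form a bounded subset of $\cS$. By \eqref{disp},
the square of the left hand side is thus at most
$C\iint(1+|t-s|)^{-3/2}|\zeta(s)||\zeta(t)|\,ds\,dt$, and Young's inequality gives
\eqref{smooth}. The assertion on $f_0$ is the dual estimate for
$g_s=k_l\hat\rho/\omega$, $l=1,2,3$.
\end{proof}

We also need the \textbf{invertibility of the frozen operator}
$\mathcal M_v\zeta=B(v)\zeta+K_v*\zeta$. Under the Wiener condition, the
corresponding fact for the linearization at a soliton goes back to \cite{IKV06}.

\begin{lemma}\label{lem:symbol}
There is $C_0$ such that $\|\zeta\|_{L^2}\le C_0\|\mathcal M_v\zeta\|_{L^2}$ for
all $\zeta\in L^2(\R;\C^3)$ and $|v|\le\vb$.
\end{lemma}
\begin{proof}
By Plancherel's theorem, it suffices to bound the inverse of the symbol
\[
M_v(\nu)=B(v)+\int_0^\infty e^{i\nu\tau}K_v(\tau)\,d\tau
=B(v)+\lim_{\varepsilon\downarrow0}\int
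\frac{kk^T|\hat\rho|^2}{\omega\,\Omega_v\,\bigl(\Omega_v^2-(\nu+i\varepsilon)^2\bigr)}\,dk,
\qquad\nu\in\R .
\]
By \eqref{kappa} and dominated convergence, $v\mapsto K_v$ is continuous into
$L^1(\R)$. Hence $M_v(\nu)$ is continuous in $(v,\nu)$, and it tends to $B(v)$ as
$|\nu|\to\infty$, uniformly for $|v|\le\vb$. By compactness, we only have to show
that each matrix $M_v(\nu)$ is invertible.

The function $\Omega_v$ has a positive definite Hessian, tends to infinity as
$|k|\to\infty$, and has the minimum $m_v=m(1-|v|^2)^{1/2}$. For $|\nu|<m_v$ the
limit integrand is positive semidefinite, so $M_v(\nu)\ge I$. By continuity this
persists for $|\nu|=m_v$. For $|\nu|>m_v$, the level set
$\Sigma=\{\Omega_v=|\nu|\}$ is a smooth compact strictly convex surface, and the
coarea formula gives
\[
\Im M_v(\nu)=\frac{\pi}{2\nu|\nu|}\int_\Sigma
\frac{kk^T|\hat\rho|^2}{\omega\,|\nabla\Omega_v|}\,dS .
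\]
Every plane meets $\Sigma$ in a set of area zero, and so does $\cZ$, by \eqref{W}.
This matrix is therefore definite. The real and imaginary parts of $M_v(\nu)$ are
symmetric, so $\Im(\bar x^TM_v(\nu)x)\ne0$ for all $x\in\C^3\setminus\{0\}$.
\end{proof}

By Theorem~\ref{thm:relax}, the coefficients in \eqref{volterra} vary arbitrarily
slowly at late times. This allows us to freeze them on long intervals and to
prove \textbf{square integrability of the acceleration}.

\begin{lemma}\label{lem:L2}
The function $z=\ddot q$ belongs to $L^2(0,\infty)$.
\end{lemma}
\begin{proof}
Extend $z$ and $f_0$ by zero to $t<0$. Let $L\ge1$, $T\ge2L$ and $t_0\ge T$, and
set
\[
v_0=v(t_0),\qquad J=[t_0-L,t_0+L],\qquad \chi(t)=(1-|t-t_0|/L)_+ .
\]
For $t\in J$ and $t-L\le s\le t$ we have
\[
|B(v(t))-B(v_0)|+|K(t,s)-K_{v_0}(t-s)|\le\delta,
\]
where $\delta=\delta(T,L)\to0$ as $T\to\infty$ for fixed $L$. Indeed, the left
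hand side is at most a constant times
$|v(t)-v_0|+|v(s)-v_0|+|q(t)-q(s)-(t-s)v_0|$, and $\dot v\to0$.

Equation \eqref{volterra} implies
\begin{align*}
\mathcal M_{v_0}(\chi z)(t)={}&\chi(t)f_0(t)+\chi(t)\bigl(B(v_0)-B(v(t))\bigr)z(t)\\
&+\chi(t)\int\bigl(K_{v_0}(t-s)-K(t,s)\bigr)z(s)\,ds\\
&+\int K_{v_0}(t-s)\bigl(\chi(s)-\chi(t)\bigr)z(s)\,ds .
\end{align*}
Put $\kappa_L(\tau)=\kappa(\tau)\min\{1,\tau/L\}$, so that
$\|\kappa_L\|_{L^1}\le CL^{-1/2}$, and
$\tilde\kappa=3\kappa_L+\delta\mathbf 1_{[0,L]}$. In the third term, the kernel
is bounded by $\delta$ for $0\le t-s\le L$ and by $2\kappa_L(t-s)$ for $t-s>L$.
In the fourth term we use
\[
|\chi(s)-\chi(t)|\le\min\{1,|t-s|/L\}\,\bigl(\mathbf 1_J(t)+\mathbf 1_J(s)\bigr).
\]
Altogether,
\[
|\mathcal M_{v_0}(\chi z)|\le
\mathbf 1_J\bigl(|f_0|+\delta|z|+\tilde\kappa*|z|\bigr)+\kappa_L*(\mathbf 1_J|z|).
\]
Lemma~\ref{lem:symbol} and Young's inequality now give
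\[
\|\chi z\|_{L^2}\le2C_0\,\|Y\|_{L^2(J)},\qquad
Y:=|f_0|+\bigl(\delta+\|\kappa_L\|_{L^1}\bigr)|z|+\tilde\kappa*|z| ,
\]
where $Y$ does not depend on $t_0$.

We square this estimate and integrate over $t_0\in[T,T']$, with $T'>T+2L$. For
$t\in[T+L,T'-L]$ we have $\int\chi(t)^2\,dt_0=2L/3$, whereas
$\int\mathbf 1_J(t)\,dt_0\le2L$ for all $t$. Since $\tilde\kappa$ vanishes on the
negative half line, we arrive at
\[
\|z\|_{L^2(T+L,T'-L)}\le4C_0\|Y\|_{L^2(0,T'+L)}
\le4C_0\bigl(\|f_0\|_{L^2}+\varepsilon\|z\|_{L^2(0,T'+L)}\bigr)
\]
with $\varepsilon=(1+L)\delta+4\|\kappa_L\|_{L^1}$. Choose first $L$ and then $T$
so large that $4C_0\varepsilon\le1/2$. The rest of the interval $(0,T'+L)$ has
length $T+3L$, and $z$ is bounded. Therefore
\[
\|z\|_{L^2(0,T'+L)}\le8C_0\|f_0\|_{L^2}+2\sqrt{T+3L}\,\sup|z| .
\]
The right hand side is finite by Lemma~\ref{lem:smooth} and independent of $T'$.
\end{proof}

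\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
By Lemmas~\ref{lem:smooth} and \ref{lem:L2}, the integral in \eqref{duhamel}
converges in $L^2(\R^3)$ as $t\to\infty$. Hence there is $b_+\in L^2$ such that
\begin{equation}\label{almost}
\|a(t)-S_{v(t)}e^{-ik\cdot q(t)}-e^{-i\omega t}b_+\|_{L^2}\to0 .
\end{equation}
We insert this into the conserved momentum $\mathcal P$. The mixed term tends to
zero by \eqref{weak}, and we obtain
\[
P(v(t))\to\mathcal P-\frac12\int\frac k\omega\,|b_+|^2\,dk,\qquad
P(v):=\frac{v}{\sqrt{1-|v|^2}}+\frac12\int\frac{k\,|\hat\rho|^2}{\omega\,\Omega_v^2}\,dk .
\]
The soliton momentum $P$ is the gradient of the strictly convex function
\[
v\mapsto-\sqrt{1-|v|^2}+\frac12\int\frac{|\hat\rho|^2}{\omega\,\Omega_v}\,dk
\]
on the open unit ball. It is thus continuous and injective, as in the massless
case \cite{KS98}. Consequently $v(t)$ has exactly one limit point $v_+$ in the
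compact set $\{|v|\le\vb\}$, that is, $\dot q(t)\to v_+$. Then
$S_{v(t)}\to S_{v_+}$ in $L^2$, and \eqref{almost} becomes \eqref{resolution},
with $\Psi_+$ the field corresponding to $b_+$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CLS08} O.~Costin, J.~L.~Lebowitz and C.~Stucchio, \emph{Ionization in a
1-dimensional dipole model}, Rev. Math. Phys., 20 (2008), pp.~835--872.

\bibitem{Goedecke} G.~H.~Goedecke, \emph{Classically radiationless motions and
possible implications for quantum theory}, Phys. Rev., 135 (1964),
pp.~B281--B288.

\bibitem{Hor90} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators I}, 2nd ed., Springer, 1990.

\bibitem{Hor97} L.~H\"ormander, \emph{Lectures on Nonlinear Hyperbolic
Differential Equations}, Springer, 1997.

\bibitem{IKM03} V.~Imaikin, A.~Komech and P.~A.~Markowich, \emph{Scattering of
solitons of the Klein-Gordon equation coupled to a classical particle}, J. Math.
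Phys., 44 (2003), pp.~1202--1217.

\bibitem{IKM04} V.~Imaikin, A.~Komech and N.~Mauser, \emph{Soliton-type
asymptotics for the coupled Maxwell-Lorentz equations}, Ann. Henri Poincar\'e, 5
(2004), pp.~1117--1135.

\bibitem{IKV06} V.~Imaikin, A.~Komech and B.~Vainberg, \emph{On scattering of
solitons for the Klein-Gordon equation coupled to a particle}, Comm. Math. Phys.,
268 (2006), pp.~321--367.

\bibitem{Kal25} B.~Kaltenbacher, \emph{Imaging nonlinearity coefficient and sound
speed with the JMGT equation in frequency domain}, arXiv preprint, December 2025.

\bibitem{Kato66} T.~Kato, \emph{Wave operators and similarity for some
non-selfadjoint operators}, Math. Ann., 162 (1966), pp.~258--279.

\bibitem{KK07} A.~I.~Komech and A.~A.~Komech, \emph{Global attractor for a
nonlinear oscillator coupled to the Klein-Gordon field}, Arch. Ration. Mech.
Anal., 185 (2007), pp.~105--142.

\bibitem{KK22} A.~Komech and E.~Kopylova, \emph{Attractors of Hamiltonian
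Nonlinear Partial Differential Equations}, Cambridge University Press, 2022.

\bibitem{KKS99} A.~Komech, M.~Kunze and H.~Spohn, \emph{Effective dynamics for a
mechanical particle coupled to a wave field}, Comm. Math. Phys., 203 (1999),
pp.~1--19.

\bibitem{KS98} A.~Komech and H.~Spohn, \emph{Soliton-like asymptotics for a
classical particle interacting with a scalar wave field}, Nonlinear Anal., 33
(1998), pp.~13--24.

\bibitem{KS00} A.~Komech and H.~Spohn, \emph{Long-time asymptotics for the
coupled Maxwell-Lorentz equations}, Comm. Partial Differential Equations, 25
(2000), pp.~559--584.

\bibitem{KSK97} A.~Komech, H.~Spohn and M.~Kunze, \emph{Long-time asymptotics for
a classical particle interacting with a scalar wave field}, Comm. Partial
Differential Equations, 22 (1997), pp.~307--335.

\bibitem{Ransford} T.~Ransford, \emph{Potential Theory in the Complex Plane},
Cambridge University Press, 1995.

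\bibitem{Schott} G.~A.~Schott, \emph{The electromagnetic field of a moving
uniformly and rigidly electrified sphere and its radiationless orbits}, Philos.
Mag., 15 (1933), pp.~752--761.

\bibitem{SW99} A.~Soffer and M.~I.~Weinstein, \emph{Resonances, radiation damping
and instability in Hamiltonian nonlinear wave equations}, Invent. Math., 136
(1999), pp.~9--74.

\bibitem{Spohn} H.~Spohn, \emph{Dynamics of Charged Particles and Their Radiation
Field}, Cambridge University Press, 2004.
\end{thebibliography}

\end{document}
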